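\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Hloc}{H^{1}_{\mathrm{loc}}}

\title{On $G$-tori and Isospectral Deformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend the linear equivalence of finite $G$-sets to tori with an affine
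group action, where it occurs in continuous families. As a result we obtain
continuous isospectral deformations of closed Riemannian $4$-manifolds, with
arbitrarily many parameters. To our knowledge, no such deformation was known
below dimension five. We also obtain isospectral deformations of compact
K\"ahler manifolds, and isospectral sets with a fixed universal cover in which
the number of homotopy types is exponential in the volume.
\end{abstract}

\section{Introduction}\label{sec:intro}

Closed Riemannian manifolds are \emph{isospectral} when their Laplace operators
have the same eigenvalues with the same multiplicities. Since Milnor's example
\cite{Mi} and Kac's question \cite{Ka}, many isospectral non-isometric manifolds
have been found, most of them by Sunada's method \cite{Su}. Parzanchevski
\cite{Pa} recast that method as the tensor product of a manifold with linearly
equivalent finite $G$-sets, and showed that every non-cyclic finite group gives
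examples if disconnected manifolds are allowed.

A finite group produces only finitely many manifolds of a given volume. A
stronger failure of spectral determination is an \emph{isospectral
deformation}, in which the metric moves continuously while the spectrum stays
fixed. There are none in negative curvature \cite{GK,CS}. The first ones were
found by Gordon and Wilson on solvmanifolds \cite{GW}, and later ones come from
Gordon's method of torus actions \cite{Go1,GGSWW,Sch1,Sch3}; see the survey
\cite{Go2}. All the examples that we know of have dimension at least five. In
dimension four the method of torus actions has given pairs of metrics
\cite{Sch2}. Here we construct deformations in dimension four, and show that
they are abundant (Theorems \ref{thm:free} and \ref{thm:covers}):

\begin{quote}
For every $k\geq2$ there is a $2$-torus bundle over the closed orientable
surface of genus $k$ on which every invariant metric lies in an isospectral
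deformation with $2k-2$ parameters.

More generally, let $M$ be any $2$-torus bundle over a closed surface whose
monodromy group is not virtually cyclic, and give it any invariant metric. Then
$M$ has finite covers which admit isospectral deformations, with a number of
parameters that grows linearly with the degree.
\end{quote}

A metric is \emph{invariant} if it is preserved by the locally defined
translations of the fibres. The deformations are \emph{strongly isospectral}:
they preserve the spectrum of every natural self-adjoint elliptic operator, such
as the Hodge Laplacian on $p$-forms. Dimensions two and three remain open, and
our method cannot reach them (Proposition \ref{prop:cyclic}).

The same construction has two further consequences. The first is that compact
K\"ahler manifolds can be deformed isospectrally (Theorem \ref{thm:kahler}); we
know of no earlier example. The second concerns the size of isospectral sets.
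The known lower bounds for the number of isospectral manifolds of volume at most
$x$ with a given symmetric universal cover are of order $x^{c\log x}$ or smaller
\cite{BGG,Mc,BL}. With a homogeneous cover we obtain exponential growth, even for
the number of homotopy types (Theorem \ref{thm:count}):

\begin{quote}
There are a homogeneous Riemannian manifold $\mathcal X$ of dimension $11$ and a
constant $\varepsilon>0$ such that, for all large $x$, $\mathcal X$ covers at
least $e^{\varepsilon x}$ closed manifolds of volume at most $x$ which are
strongly isospectral and pairwise not homotopy equivalent.
\end{quote}

The principle behind the construction is not new. DeTurck and Gordon \cite{DG}
and B\'erard \cite{Be} showed that representation equivalent lattices in a Lie
group of isometries give isospectral quotients. Our Theorem \ref{thm:iso} is an
instance of this, which we prove directly by decomposing under a torus action,
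as in \cite{Go1}. Our contribution is the choice of the group. The deformations
of \cite{GW} use almost inner automorphisms of connected solvable groups, which
need at least five dimensions in the known examples. We use the extension of a
torus by an infinite discrete group. If the discrete group is free and acts by
hyperbolic matrices, then the analogue of Sunada's condition holds
automatically, and a $2$-torus is enough.

\subsection{Example}\label{sub:example}

Let $T=\R^{2}/\Z^{2}$, and let
\begin{equation}\label{eq:ab}
\alpha=\begin{pmatrix}2&3\\1&2\end{pmatrix},\qquad
\beta=\begin{pmatrix}5&24\\1&5\end{pmatrix}.
\end{equation}
These matrices generate a free group in which no element other than the identity
has the eigenvalue $1$ (Section \ref{sub:free}). Cut a Riemannian surface of
genus two along two disjoint simple closed curves $C_{1},C_{2}$, so that what
remains is a connected surface $\Sigma$. For $w\in T$, let $M_{w}$ be the closed
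$4$-manifold obtained by regluing $\Sigma\times T$ with
\[
v\mapsto\alpha v\quad\text{over }C_{1},\qquad
v\mapsto\beta v+w\quad\text{over }C_{2}.
\]
Give the fibres flat metrics that vary smoothly over $\Sigma$ and match under
$\alpha$ and $\beta$, and make the two factors orthogonal. Translations preserve
flat metrics, so the same data define a smooth metric on every $M_{w}$.

Expand a function on $M_{w}$ in a Fourier series along the fibres. The constant
mode does not notice $w$. Any other mode turns into a different mode when it
crosses $C_{1}$ or $C_{2}$, and on crossing $C_{2}$ it also picks up a phase that
depends on $w$. No nontrivial word in $\alpha,\beta$ brings the mode back to
itself. The modes are therefore coupled along trees, and on a tree all phases can
be removed. So the $M_{w}$ are isospectral. Their geometry does change. For
instance, $M_{0}$ contains the closed horizontal surface $\{v=0\}$, whereas
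$M_{w}$ contains no closed horizontal surface if $w$ has infinite order.

\medskip

Section \ref{sec:tori} introduces $G$-tori and decides when they are linearly
equivalent. Section \ref{sec:spectrum} shows that linearly equivalent $G$-tori
give isospectral manifolds, proves a converse, and shows that the resulting
deformations are nontrivial. Section \ref{sec:construction} constructs the
deformations, and Section \ref{sec:count} counts homotopy types. Section
\ref{sec:general} lists some questions.

\section{$G$-tori}\label{sec:tori}

Throughout, $T=\R^{n}/\Z^{n}$ is written additively, $\Pi$ is a finitely generated
group acting on $T$ through a homomorphism $\Pi\to\GL_{n}(\Z)$, and
$G=T\rtimes\Pi$. The image $\Lambda$ of $\Pi$ in $\GL_{n}(\Z)$ is the
\emph{monodromy group}. The group $\Pi$ acts from the right on the characters
$\chi:T\to\mathrm U(1)$, by $(\chi\gamma)(v)=\chi(\gamma v)$.

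\subsection{$G$-tori and cocycles}

A \emph{$G$-torus} is a $G$-space on which $T$ acts simply transitively. The
stabilizer of a point in it has the form
\[
\Pi_{c}=\{(c(\gamma),\gamma)\mid\gamma\in\Pi\},
\]
where $c:\Pi\to T$ is a \emph{cocycle}, that is,
$c(\gamma\delta)=c(\gamma)+\gamma c(\delta)$. We write $X_{c}=G/\Pi_{c}$. As a
space $X_{c}$ is $T$, on which $T$ acts by translations and $\gamma\in\Pi$ acts by
\begin{equation}\label{eq:affine}
v\mapsto\gamma v-c(\gamma).
\end{equation}
Moving the base point changes $c$ by a coboundary, so $G$-tori are classified by
$H^{1}(\Pi,T)$. In particular, $X_{c}\cong X_{0}$ exactly when $\Pi$ has a fixed
point in $X_{c}$.

\subsection{Linearly equivalent $G$-tori}

For the permutation representation only the fixed points of individual elements
matter, just as for finite $G$-sets.

\begin{prop}\label{prop:equiv}
For a cocycle $c:\Pi\to T$ the following are equivalent.
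\begin{enumerate}
\item $L^{2}(X_{c})\cong L^{2}(X_{0})$ as unitary representations of $G$.
\item Every $\gamma\in\Pi$ has a fixed point in $X_{c}$, that is,
$c(\gamma)\in(1-\gamma)T$.
\item $\chi(c(\gamma))=1$ whenever $\chi\gamma=\chi$.
\item There is a function $\xi$ from the characters of $T$ to $\mathrm U(1)$ with
\begin{equation}\label{eq:xi}
\xi(\chi\gamma)=\xi(\chi)\,\chi(c(\gamma))\qquad\text{for all }\chi,\gamma.
\end{equation}
\end{enumerate}
It is enough to check (3) for one character in each $\Pi$-orbit.
\end{prop}

\begin{proof}
The characters that vanish on the closed subgroup $(1-\gamma)T$ are those fixed by
$\gamma$. So (2) and (3) are equivalent by duality. Clearly (4) implies (3).

Suppose that (3) holds for one character $\chi_{0}$ in each orbit, and put
$\xi(\chi_{0}\gamma)=\chi_{0}(c(\gamma))$. This is well defined, because
$\chi_{0}\delta=\chi_{0}$ gives
\[
\chi_{0}(c(\delta\gamma))=\chi_{0}(c(\delta))\,(\chi_{0}\delta)(c(\gamma))
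=\chi_{0}(c(\gamma)).
\]
The cocycle identity then gives \eqref{eq:xi}, and (4) holds.

Finally, a unitary map $L^{2}(X_{0})\to L^{2}(X_{c})$ that commutes with $T$
multiplies each character $\chi$ by a number of modulus one, which we call
$\xi(\chi)^{-1}$. Pulling back by \eqref{eq:affine} sends $\chi$ to
$\chi(c(\gamma))^{-1}\cdot\chi\gamma$. So the map commutes with $\Pi$ exactly when
\eqref{eq:xi} holds, and (1) is equivalent to (4).
\end{proof}

\begin{defn}
A cocycle as in Proposition \ref{prop:equiv} is \emph{locally trivial}, and $X_{c}$
is then \emph{linearly equivalent} to $X_{0}$. A real cocycle $a:\Pi\to\R^{n}$ is
\emph{locally trivial} if $a(\gamma)\in(1-\gamma)\R^{n}$ for every $\gamma$. The
classes of such real cocycles form a linear subspace $\Hloc(\Pi,\R^{n})$ of
$H^{1}(\Pi,\R^{n})$.
\end{defn}

A locally trivial real cocycle reduces modulo $\Z^{n}$ to a locally trivial
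cocycle with values in $T$. The condition at $\gamma$ says that $\gamma$ has a
fixed point in the affine action on $\R^{n}$ defined by $a$, so it passes from
$\gamma$ to its powers and conjugates. It is empty if $\gamma$ does not have the
eigenvalue $1$. It forces $a$ to vanish on the kernel of $\Pi\to\Lambda$.
Consequently, composition with $\Pi\to\Lambda$ gives an isomorphism
\begin{equation}\label{eq:inflation}
\Hloc(\Lambda,\R^{n})\cong\Hloc(\Pi,\R^{n}).
\end{equation}

\begin{rem*}
With a finite abelian group in place of $T$, locally trivial cocycles are a
classical source of Gassmann--Sunada pairs. The pair in
$\Z/8\Z\rtimes\Aut(\Z/8\Z)$ is of this kind.
\end{rem*}

\section{Action and spectrum}\label{sec:spectrum}

\subsection{Torus bundles and their twists}

Let $B$ be a closed connected manifold with universal cover $\widetilde B$, and
let $\Pi=\pi_{1}(B)$. Let $\pi:P\to\widetilde B$ be a principal $T$-bundle on which
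the action of $T$, written $p\mapsto v+p$, extends to an action of $G$ that covers
the deck transformations of $\widetilde B$. We call $M=P/\Pi$ a \emph{torus
bundle} over $B$. Every smooth fibre bundle with fibre $T^{2}$ has this form,
since its structure group reduces to $T^{2}\rtimes\GL_{2}(\Z)$.

A metric $g$ on $M$ is \emph{invariant} if its lift to $P$, also denoted by $g$, is
$T$-invariant. Such metrics exist, by averaging over $T$. An invariant metric
induces a metric on $B$ for which $M\to B$ is a Riemannian submersion. Vectors
orthogonal to the fibres are called \emph{horizontal}.

We call $(M,g)$ \emph{split} if $P=\widetilde B\times T$, with
$\gamma(b,v)=(\gamma b,\gamma v)$, and the two factors are orthogonal. A split
metric consists of a metric on $B$ and an equivariant family of flat metrics
$g_{b}$ on $T$, indexed by $b\in\widetilde B$. By a partition of unity, such a
family exists for every homomorphism $\Pi\to\GL_{n}(\Z)$.

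Fix an invariant metric, so that $G$ acts on $P$ by isometries. Following
\cite{Pa}, we tensor $P$ with a $G$-torus. The result is the \emph{twist}
\[
M_{c}=P\times_{G}X_{c}=(P\times X_{c})/G\cong P/\Pi_{c}.
\]
Since $\Pi_{c}$ acts freely and cocompactly on $\widetilde B$, this is a closed
Riemannian manifold, and $M_{0}=M$.

\begin{thm}\label{thm:iso}
Let $c$ be locally trivial, and let $D$ be a $G$-invariant self-adjoint elliptic
differential operator on a $G$-equivariant Hermitian vector bundle over $P$. Then
the operators induced by $D$ on $M$ and on $M_{c}$ have the same spectrum. In
particular, $M$ and $M_{c}$ are strongly isospectral.
\end{thm}

\begin{proof}
For a smooth section $s$ over $P$ put
$s_{\chi}=\int_{T}\overline{\chi(v)}\,v^{*}s\,dv$, so that
$v^{*}s_{\chi}=\chi(v)s_{\chi}$. Integration by parts in $v$ shows that on compact
sets $s_{\chi}$ and all its derivatives decay faster than any power of $|\chi|$.
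So $s=\sum_{\chi}s_{\chi}$, and for $\xi$ as in \eqref{eq:xi} the series
\[
\mathcal Ts=\sum_{\chi}\xi(\chi)\,s_{\chi}
\]
converges in $C^{\infty}$. The map $\mathcal T$ is a bijection of the space of
smooth sections, and its inverse is the multiplier $\overline\xi$. It commutes with
$D$, because $D$ commutes with $T$.

We have $\gamma^{*}s_{\chi}=(\gamma^{*}s)_{\chi\gamma}$. Hence $s$ is
$\Pi_{c}$-invariant if and only if
\begin{equation}\label{eq:invariance}
s_{\chi\gamma}=\chi(c(\gamma))\,\gamma^{*}s_{\chi}\qquad\text{for all }\chi,\gamma.
\end{equation}
By \eqref{eq:xi}, $s$ satisfies \eqref{eq:invariance} for the zero cocycle if and
only if $\mathcal Ts$ satisfies it for $c$. Thus $\mathcal T$ is a bijection from
the smooth sections over $M$ to those over $M_{c}$, and it maps each eigenspace of
$D$ onto the corresponding eigenspace.
\end{proof}

For split metrics the condition is also necessary, even for the spectrum on
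functions alone.

\begin{prop}\label{prop:converse}
If $(M,g)$ is split and $M_{c}$ is isospectral to $M$, then $c$ is locally trivial.
\end{prop}

\begin{proof}
On functions of the form $F(b)\chi(v)$ the Laplacian acts as
\[
H_{\chi}F=-\omega^{-1}\operatorname{div}(\omega\nabla F)+\lambda_{\chi}(b)F,
\]
where $\omega(b)=\vol(T,g_{b})$ and $\lambda_{\chi}(b)\geq0$ is the eigenvalue of
$\chi$ on $(T,g_{b})$. The heat kernel $k_{\chi}$ of $H_{\chi}$ on $\widetilde B$,
taken with respect to $\omega\,db$, is strictly positive.

Choose one $\chi$ in each $\Pi$-orbit. Let $\Pi^{\chi}$ be its stabilizer, and let
$\mathcal F_{\chi}\subset\widetilde B$ be a fundamental domain for $\Pi^{\chi}$. By
\eqref{eq:invariance}, $L^{2}(M_{c})$ is the direct sum, over these $\chi$, of the
spaces of functions $F$ that are square integrable on $\mathcal F_{\chi}$ and
satisfy $F(\gamma b)=\overline{\chi(c(\gamma))}F(b)$ for $\gamma\in\Pi^{\chi}$. The
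method of images gives the heat trace of $M_{c}$ as
\[
\sum_{\chi}\sum_{\gamma\in\Pi^{\chi}}\chi(c(\gamma))
\int_{\mathcal F_{\chi}}k_{\chi}(t,b,\gamma b)\,\omega\,db .
\]
All the integrals are positive. Their sum is the heat trace of $M$, so the series
converges absolutely. The two traces can therefore agree only if every
coefficient $\chi(c(\gamma))$ equals $1$. This is condition (3) of Proposition
\ref{prop:equiv}.
\end{proof}

\subsection{Non-isometry}

It remains to show that twisting changes the isometry class. We use a strict
notion of a nontrivial family.

\begin{defn}
An \emph{isospectral deformation with $d$ parameters} is a smooth family
$(g_{a})_{a\in\R^{d}}$ of strongly isospectral metrics on a closed manifold, such
that every isometry class occurs for only finitely many $a$ in each bounded
subset of $\R^{d}$.
\end{defn}

The twists by real cocycles can all be realized on the manifold $M$. Given a
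cocycle $a:\Pi\to\R^{n}$, use a partition of unity to choose a smooth map
$f_{a}:\widetilde B\to\R^{n}$, depending linearly on $a$, with
\begin{equation}\label{eq:f}
f_{a}(\gamma b)=\gamma f_{a}(b)+a(\gamma).
\end{equation}
The diffeomorphism $\Phi_{a}(p)=f_{a}(\pi p)+p$ of $P$ commutes with $T$ and
conjugates the action of $\Pi$ to that of $\Pi_{c}$, where $c=a\bmod\Z^{n}$. Hence
\[
g_{a}=\Phi_{a}^{*}g
\]
is an invariant metric on $M$, and $(M,g_{a})$ is isometric to $M_{c}$. It depends
smoothly on $a$, and $g_{a+a'}=\Phi_{a'}^{*}g_{a}$.

\begin{thm}\label{thm:deform}
Let $g$ be an invariant metric on a torus bundle $M\to B$. Assume that $B$ has no
nonzero Killing field, or that the horizontal distribution is integrable. Then $g$
lies in an isospectral deformation with $\dim\Hloc(\Lambda,\R^{n})$ parameters.
\end{thm}

\begin{proof}
Choose a space $V$ of locally trivial real cocycles that maps isomorphically onto
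$\Hloc(\Pi,\R^{n})$. By \eqref{eq:inflation} it has the stated dimension, and by
Theorem \ref{thm:iso} the metrics $g_{a}$, $a\in V$, are strongly isospectral.

We use the following theorem of Ebin \cite{Eb}. For large $s$, the orbit of a
smooth metric $h$ under the $H^{s+1}$ diffeomorphisms is a closed embedded
submanifold of the space of $H^{s}$ metrics, and its tangent space at $h$ consists
of the Lie derivatives $\mathcal L_{Y}h$.

Suppose that infinitely many $g_{a_{j}}$, with $a_{j}$ bounded, lie in one orbit.
After passing to a subsequence, $a_{j}\to a_{\infty}$ with $a_{j}\neq a_{\infty}$,
and $(a_{j}-a_{\infty})/|a_{j}-a_{\infty}|$ tends to some nonzero $a\in V$. The
metric $g_{a_{\infty}}$ lies in the same orbit and satisfies the hypotheses of the
theorem, so we may assume that $a_{\infty}=0$. The derivative of $g_{ta}$ at $t=0$
is then tangent to the orbit.

For a map $\phi:\widetilde B\to\R^{n}$, let $\phi^{\#}$ be the vertical vector field
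on $P$ given at $p$ by the infinitesimal action of $\phi(\pi p)$. The flow of
$f_{a}^{\#}$ is $\Phi_{ta}$. So there is a $\Pi$-invariant vector field $Y$ on $P$
with
\begin{equation}\label{eq:lie}
\mathcal L_{Y}g=\mathcal L_{f_{a}^{\#}}g .
\end{equation}
The right side is $T$-invariant and $\Pi$ normalizes $T$. After averaging we may
therefore assume that $Y$ is also $T$-invariant. Then $Y=Y_{h}+u^{\#}$, where
$Y_{h}$ is the horizontal lift of a vector field $\overline Y$ on $B$, and
$u:\widetilde B\to\R^{n}$ satisfies $u(\gamma b)=\gamma u(b)$.

Let $H,H'$ be horizontal lifts of vector fields on $\widetilde B$, and let
$w\in\R^{n}$ be constant. Since $[H,w^{\#}]=0$, we have
\begin{gather*}
(\mathcal L_{\phi^{\#}}g)(H,H')=0,\qquad
(\mathcal L_{\phi^{\#}}g)(H,w^{\#})=g\bigl((d\phi(\pi_{*}H))^{\#},w^{\#}\bigr),\\
(\mathcal L_{Y_{h}}g)(H,w^{\#})=-g([Y_{h},H],w^{\#}).
\end{gather*}
Evaluating \eqref{eq:lie} on $(H,H')$ shows that $\overline Y$ is a Killing field.
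Under the first hypothesis $Y_{h}=0$, and under the second $[Y_{h},H]$ is
horizontal. In both cases $(\mathcal L_{Y_{h}}g)(H,w^{\#})=0$. Evaluating
\eqref{eq:lie} on $(H,w^{\#})$ now gives $du=df_{a}$, so $f_{a}-u$ is a constant
$w_{0}$. By \eqref{eq:f}, $a(\gamma)=w_{0}-\gamma w_{0}$. Thus $a$ is a coboundary,
contrary to the choice of $V$.
\end{proof}

The first hypothesis holds for every metric when $B$ is a surface of negative
Euler characteristic, since such a surface has a finite isometry group. The second
holds for every split metric.

\section{Construction of deformations}\label{sec:construction}

By Theorem \ref{thm:deform}, we need groups $\Lambda\leq\GL_{n}(\Z)$ for which
$\Hloc(\Lambda,\R^{n})$ is large.

\subsection{Virtually cyclic groups}

Cyclic groups give nothing, as is also the case for finite $G$-sets \cite{Pa}.

\begin{prop}\label{prop:cyclic}
If $\Lambda$ is virtually cyclic, then $\Hloc(\Lambda,\R^{n})=0$. This applies to
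every torus bundle of total dimension at most three.
\end{prop}

\begin{proof}
Consider the affine action on $\R^{n}$ defined by a locally trivial cocycle. A
cyclic subgroup of finite index has a fixed point. The $\Lambda$-orbit of this
point is finite, and its barycentre is fixed by $\Lambda$. So the cocycle is a
coboundary. In total dimension at most three, either $n\leq1$ and $\Lambda$ is
finite, or $\dim B\leq1$ and $\Lambda$ is cyclic.
\end{proof}

\subsection{Free groups}\label{sub:free}

For $j\geq1$ put $m_{j}=3j-1$ and
\[
\alpha_{j}=\begin{pmatrix}m_{j}&m_{j}^{2}-1\\1&m_{j}\end{pmatrix}\in\SL_{2}(\Z).
\]
The first two of these are the matrices \eqref{eq:ab}. As a M\"obius
transformation, $\alpha_{j}(z)=m_{j}-1/(z+m_{j})$. It maps the exterior of the disc
$|z+m_{j}|\leq1$ onto the interior of the disc $|z-m_{j}|\leq1$. All these closed
discs are disjoint. So $\Lambda_{k}=\langle\alpha_{1},\ldots,\alpha_{k}\rangle$ is a
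Schottky group: it is free of rank $k$, and every nontrivial element is
hyperbolic. In particular no nontrivial element has the eigenvalue $1$, and
\emph{every} cocycle of $\Lambda_{k}$ is locally trivial.

A cocycle of a free group can be prescribed arbitrarily on the generators, and
here the coboundaries form a plane. Therefore
\begin{equation}\label{eq:dim}
\dim\Hloc(\Lambda_{k},\R^{2})=2k-2 .
\end{equation}

\begin{thm}\label{thm:free}
Let $k\geq2$.
\begin{enumerate}
\item There is a $2$-torus bundle over the closed orientable surface of genus $k$
on which every invariant metric lies in an isospectral deformation with $2k-2$
parameters.
\item Let $B$ be any closed Riemannian manifold whose fundamental group has a free
quotient of rank $k$. Then some $2$-torus bundle over $B$ carries an isospectral
deformation with $2k-2$ parameters, all of whose metrics submerge onto the given
metric of $B$.
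\end{enumerate}
In particular, every dimension from four on has isospectral deformations with
arbitrarily many parameters.
\end{thm}

\begin{proof}
The fundamental group of the surface of genus $k$ maps onto a free group of rank
$k$. So in both cases there is a surjection $\pi_{1}(B)\to\Lambda_{k}$, and we take
$M=(\widetilde B\times T)/\pi_{1}(B)$. Apply Theorem \ref{thm:deform} and
\eqref{eq:dim}, to an arbitrary invariant metric in (1) and to a split metric in
(2). For the last statement, let $B$ be the product of the surface with a closed
manifold of the required dimension.
\end{proof}

For $k=2$, the cocycles with $a(\alpha)=0$ form a complement to the coboundaries.
They give the manifolds $M_{w}$ of Section \ref{sub:example}, with
$w=a(\beta)\bmod\Z^{2}$.

\subsection{Groups that are not virtually cyclic}

A general monodromy group may contain unipotent matrices. These impose conditions
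on a locally trivial cocycle, but not many.

\begin{thm}\label{thm:covers}
Let $M$ be a $2$-torus bundle over a closed surface, with an invariant metric. If
the monodromy group is not virtually cyclic, then there is an integer $N$ such
that, for every $m\geq3$, $M$ has a connected Riemannian cover of degree $Nm$ which
lies in an isospectral deformation with at least $m-2$ parameters.
\end{thm}

\begin{proof}
Let $\Lambda_{0}$ be the kernel of reduction modulo $3$ on $\Lambda$, and let $N$ be
its index. The group $\Lambda_{0}$ lies in $\SL_{2}(\Z)$ and is torsion-free and
finitely generated. So it is free, and by hypothesis its rank is at least two. Let
$\Lambda'\leq\Lambda_{0}$ have index $m$. It is free of rank $k\geq m+1$.

The quotient of the hyperbolic plane by $\Lambda'$ is a surface with fundamental
group of rank $k$, so it has at most $k+1$ cusps. Let $u_{1},\ldots,u_{p}$ generate
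the cusp subgroups. A nontrivial element of $\Lambda'$ with the eigenvalue $1$ is
parabolic, hence conjugate to a power of some $u_{i}$. So a cocycle $a$ is locally
trivial as soon as $a(u_{i})\in(1-u_{i})\R^{2}$ for all $i$. Since $u_{i}\neq1$,
each $i$ imposes at most one linear condition. The cocycles form a space of
dimension $2k$, and the coboundaries one of dimension at most $2$. Therefore
\[
\dim\Hloc(\Lambda',\R^{2})\geq2k-(k+1)-2\geq m-2 .
\]
Let $\Pi'$ be the preimage of $\Lambda'$ in $\Pi$. Then $P/\Pi'$ is a cover of $M$
of degree $Nm$, and it is a torus bundle with monodromy group $\Lambda'$. The
fundamental group of its base maps onto a non-abelian free group, so the base has
negative Euler characteristic. Theorem \ref{thm:deform} applies.
\end{proof}

Together with Proposition \ref{prop:cyclic} this gives a dichotomy.

\begin{cor}
A finitely generated group $\Lambda\leq\GL_{2}(\Z)$ has a subgroup $\Lambda'$ of
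finite index with $\Hloc(\Lambda',\R^{2})\neq0$ if and only if it is not virtually
cyclic.
\end{cor}

\begin{rem*}
If $\Lambda$ has finite index in $\SL_{2}(\Z)$, then $\Hloc(\Lambda,\R^{2})$ is the
parabolic cohomology of $\Lambda$. By the Eichler--Shimura isomorphism
\cite[Chapter 8]{Sh}, the deformation is then parametrized by the cusp forms of
weight three for $\Lambda$.
\end{rem*}

\subsection{K\"ahler manifolds}

The next examples are twists of Kuga's families of abelian surfaces \cite{Ku}.

\begin{thm}\label{thm:kahler}
For arbitrarily large $d$ there is an isospectral deformation with $d$ parameters
that consists of compact, locally homogeneous K\"ahler manifolds of complex
dimension three. The spectrum on $(p,q)$-forms is constant along it, for all $p$
and $q$.
\end{thm}

\begin{proof}
Let $\mathcal O$ be an order in an indefinite quaternion division algebra over
$\Q$, regarded as a lattice in $M_{2}(\R)$. Its elements of norm one form a
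cocompact lattice in $\SL_{2}(\R)$ \cite[Chapter 8]{MR}. Let $\Pi$ be a torsion-free
subgroup of finite index. Then $B=\mathbb H^{2}/\Pi$ is a closed surface, and its
genus $k$ can be made arbitrarily large.

Let $\Pi$ act on $T=M_{2}(\R)/\mathcal O$ by left multiplication. For $\gamma\neq1$
the element $1-\gamma$ of the division algebra is invertible. So every cocycle is
locally trivial, and the invariants and coinvariants of $\Pi$ in $M_{2}(\R)$
vanish. By Poincar\'e duality $H^{0}=H^{2}=0$, and the Euler characteristic gives
$\dim\Hloc(\Pi,M_{2}(\R))=4(2k-2)$.

On $\mathbb H^{2}\times M_{2}(\R)$, with points $(\tau,v)$ and $\tau=x+iy$, put
\[
z_{j}=v_{1j}-\tau v_{2j},\qquad\theta_{j}=dv_{1j}-\tau\,dv_{2j}\qquad(j=1,2).
\]
Take $(\tau,z_{1},z_{2})$ as complex coordinates. Then
$\theta_{j}=dz_{j}+v_{2j}\,d\tau$ has type $(1,0)$, so the metric
\[
g=\frac{|d\tau|^{2}}{y^{2}}+\frac{|\theta_{1}|^{2}+|\theta_{2}|^{2}}{y}
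\]
is Hermitian. Its fundamental form is
$y^{-2}dx\wedge dy-\sum_{j}dv_{1j}\wedge dv_{2j}$, which is closed.

A matrix in $\SL_{2}(\R)$ with bottom row $(r,s)$ divides $z_{j}$ and $\theta_{j}$
by $r\tau+s$, and divides $y$ by $|r\tau+s|^{2}$. A translation of $v$ fixes
$\theta_{j}$ and adds an affine function of $\tau$ to $z_{j}$. So
$M_{2}(\R)\rtimes\SL_{2}(\R)$ acts transitively by holomorphic isometries. In
particular $g$ defines a split metric on $(\mathbb H^{2}\times T)/\Pi$, and all of
its twists are locally homogeneous K\"ahler manifolds. Theorem \ref{thm:deform}
gives a deformation with $8k-8$ parameters. The Laplacian on $(p,q)$-forms is
$G$-invariant, so Theorem \ref{thm:iso} applies to it.
\end{proof}

\section{Counting homotopy types}\label{sec:count}

So far we have stayed in the identity component of $H^{1}(\Pi,T)$, where the twists
are diffeomorphic. The other components change the fundamental group. To find many
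of them, we use coefficients whose real cohomology vanishes, so that the integral
cohomology consists of torsion. This way of producing torsion is familiar from
\cite{BV}.

We need three known facts about a torsion-free cocompact lattice
$\Pi\leq\SL_{2}(\C)$, with $B=\mathbb H^{3}/\Pi$.
\begin{enumerate}
\item[(a)] Some subgroup of finite index in $\Pi$ maps onto a free group of rank
two \cite{Ag}.
\item[(b)] $H^{1}(\Pi,\C^{2})=0$ for the standard representation \cite{Ra,MP}.
\item[(c)] $|\Out(\Pi)|\leq C_{0}\vol B$ for an absolute constant $C_{0}$. Indeed,
$\Out(\Pi)$ is the isometry group of $B$ by Mostow rigidity, and the volumes of
hyperbolic $3$-orbifolds are bounded below \cite{KM}.
\end{enumerate}

Identify $\mathbb H^{3}$ with $\SL_{2}(\C)/\mathrm{SU}(2)$. Let
$\mathcal X=\mathbb H^{3}\times M_{2}(\C)$, with orthogonal factors, the hyperbolic
metric on the first factor, and the metric $\|h^{-1}dv\|^{2}$ on the fibre over
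$h\,\mathrm{SU}(2)$. Here $\|\cdot\|$ is the Hilbert--Schmidt norm. The group
$M_{2}(\C)\rtimes\SL_{2}(\C)$ acts transitively on $\mathcal X$ by isometries.

\begin{thm}\label{thm:count}
There is $\varepsilon>0$ such that, for all large $x$, there are at least
$e^{\varepsilon x}$ closed manifolds with Riemannian universal cover $\mathcal X$
and volume at most $x$ which are strongly isospectral and pairwise not homotopy
equivalent.
\end{thm}

\begin{proof}
\emph{The manifolds.} Let $\mathcal O$ be an order in a quaternion division algebra
over $\Q(i)$, regarded as a lattice of rank $8$ in $M_{2}(\C)$. Its elements of norm
one that are congruent to $1$ modulo $3\mathcal O$ form a torsion-free cocompact
lattice in $\SL_{2}(\C)$ \cite[Chapter 8]{MR}. By (a), a subgroup of finite index in
this lattice maps onto a free group of rank two. Let $\Pi$ be the preimage of a
subgroup of index $m$ in the free group. Then $\Pi$ maps onto a free group of rank
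$m+1$, and the volume of $B=\mathbb H^{3}/\Pi$ is a constant multiple of $m$.

Let $\Pi$ act on $T=M_{2}(\C)/\mathcal O$ by left multiplication. The metric of
$\mathcal X$ gives a split metric on $(\mathbb H^{3}\times T)/\Pi$. For $\gamma\neq1$
the element $1-\gamma$ is invertible in the algebra, so $(1-\gamma)T=T$. Hence every
cocycle $c:\Pi\to T$ is locally trivial, and all the twists $M_{c}$ are strongly
isospectral. They are covered by $\mathcal X$, and their common volume is $C_{1}m$
for a constant $C_{1}$.

\emph{Extension classes.} The group $\pi_{1}(M_{c})$ is the preimage of $\Pi_{c}$ in
$M_{2}(\C)\rtimes\Pi$. It is an extension of $\Pi$ by $\mathcal O$, whose class is the
image of $[c]$ under the connecting map
\[
H^{1}(\Pi,T)\to H^{2}(\Pi,\mathcal O).
\]
This map is injective by (b), because $M_{2}(\C)\cong\C^{2}\oplus\C^{2}$ as a
$\Pi$-module.

The group $\Pi$ acts trivially on the $3$-torsion $T[3]\cong(\Z/3\Z)^{8}$. So
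$H^{1}(\Pi,T[3])=\Hom(\Pi,T[3])$, and this group has at least $3^{8(m+1)}$ elements.
The exact sequence $0\to T[3]\to T\xrightarrow{3}T\to0$ shows that the kernel of its
map to $H^{1}(\Pi,T)$ is $T^{\Pi}/3T^{\Pi}$. The fixed subgroup $T^{\Pi}$ is a finite
subgroup of an $8$-torus, so this kernel has at most $3^{8}$ elements. The twists
thus realize at least $3^{8m}$ distinct classes in $H^{2}(\Pi,\mathcal O)$, all of
them killed by $3$.

\emph{Isomorphism types.} The group $\Pi$ has no nontrivial abelian normal subgroup.
So $\mathcal O$ is the largest abelian normal subgroup of $\pi_{1}(M_{c})$. An
isomorphism $\pi_{1}(M_{c})\to\pi_{1}(M_{c'})$ therefore induces a pair
\[
(\varphi,\psi)\in\Aut(\Pi)\times\Aut(\mathcal O),\qquad
\psi(\gamma v)=\varphi(\gamma)\psi(v),
\]
which carries the first extension class to the second. Such pairs form a group
acting on $H^{2}(\Pi,\mathcal O)$, and the pairs given by elements of $\Pi$ act
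trivially. Modulo these, the pairs with $\varphi=1$ form a subgroup of index at most
$|\Out(\Pi)|$. For these pairs $\psi$ lies in $\End_{\Pi}(\mathcal O)$, a free abelian
group of rank at most $64$, and its action on a class killed by $3$ depends only on
$\psi$ modulo $3\End_{\Pi}(\mathcal O)$. By (c), the orbit of such a class has at most
$3^{64}|\Out(\Pi)|\leq C_{2}m$ elements, for a constant $C_{2}$.

The twists therefore have at least $3^{8m}/(C_{2}m)$ pairwise non-isomorphic
fundamental groups. Taking $m=\lfloor x/C_{1}\rfloor$ proves the theorem.
\end{proof}

\section{Generalizations}\label{sec:general}

The proof of Theorem \ref{thm:iso} uses only that the operator commutes with $G$.
It therefore applies equally to Schr\"odinger operators with potentials pulled back
from $B$, and to torus bundles over a base with boundary, under Dirichlet or Neumann
conditions. The torus could also be replaced by other compact homogeneous spaces,
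such as nilmanifolds. It would be interesting to know which of these carry
continuous families of linearly equivalent affine actions.

Three questions are left open. The first is whether closed manifolds of dimension
two or three admit isospectral deformations; by Proposition \ref{prop:cyclic},
locally trivial twists cannot provide them. The second is whether a deformation in
dimension four can change the local geometry, since all of ours keep the Riemannian
universal cover fixed. Finally, Theorem \ref{thm:free} shows that the number of
parameters cannot be bounded in terms of the dimension, but our families have more
parameters only when the topology is more complicated. We do not know whether a
single closed manifold can carry isospectral deformations with arbitrarily many
parameters.

\end{document}
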